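\documentclass[reqno]{amsart}
\usepackage[left=3.1cm, right=3.1cm, bottom=4cm]{geometry}
\usepackage{amssymb,bm,hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\rd{{\rm rd}}
\def\Nm{{\rm N}}
\def\p{\mathfrak{p}}
\def\PP{\mathfrak{P}}
\renewcommand{\d}{\text{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\mc}{\mathcal}
\newcommand{\x}{{\bm x}}
\newcommand{\y}{{\bm y}}
\newcommand{\z}{{\bm z}}
\newcommand{\h}{{\bm h}}
\newcommand{\bb}{{\bm b}}
\newcommand{\bxi}{{\bm \xi}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Sign uncertainty and Dedekind zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

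\begin{document}

\subjclass[2010]{11R42, 11M20, 11R29, 11R44, 42B10}
\keywords{Sign uncertainty, Siegel zeros, Brauer--Siegel conjecture, CM fields, discriminant bounds.}

\begin{abstract}
We prove that the Dedekind zeta function of a number field $K\neq\Q$ has no zero within distance $c/\log d_K$ of $s=1$, where $c>0$ is an absolute constant. No assumption is made on the degree or on the Galois group. The uniformity in the degree comes from a zero estimate for polynomials, modeled on the sign uncertainty principle for bandlimited functions. We deduce the generalized Brauer--Siegel conjecture of Tsfasman and Vl\u{a}du\c{t}, and Stark's conjecture that only finitely many CM fields have a given class number. By a separate argument, we show that Odlyzko's unconditional asymptotic lower bound for root discriminants is not sharp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
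The sign uncertainty principle has been tied to number fields from its beginning. Bourgain, Clozel and Kahane \cite{BCK} considered non-zero, real and even functions $F$ on $\R^n$ such that $F$ and $\widehat F$ are non-positive at the origin and non-negative outside a ball of radius $r$, and proved that $r^2\ge n/(2\pi e)$. Let $K$ be a number field of degree $n=r_1+2r_2$, let $d_K$ be the absolute value of its discriminant, and let $\rd_K:=d_K^{1/n}$. Inserting a Schwartz function of this kind into Tate's integral, they showed that $\zeta_K$ has no zero in $(0,1)$ when $r^2<n/\rd_K$.

\smallskip

This criterion can apply only when $\rd_K<2\pi e$. That leaves finitely many fields, because of Odlyzko's bound (see \cite{Od2,Po})
\begin{equation}\label{odlyzko}
\rd_K\ \ge\ 4\pi e^{\gamma}\,e^{r_1/n}-o(1)\qquad (n\to\infty),
\end{equation}
where $\gamma$ is Euler's constant. Two questions about fields of large degree therefore remain. How close to $1$ can a real zero of $\zeta_K$ be? Can \eqref{odlyzko} be improved without the Generalized Riemann Hypothesis (GRH)? We address both here.

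\smallskip

Our starting point is the work of Carneiro, Ismoilov and Ramos \cite{CIR} on sign uncertainty for bandlimited functions, with applications to low-lying zeros of $L$-functions. They show that the best test functions have the shape $(x^2-r^2)|U(x)|^2$, so that the last sign change is governed by the operator of multiplication by $x$ on a Hilbert space of entire functions. We use test functions of this shape to locate algebraic integers at which a given polynomial does not vanish.

\subsection{Real zeros of Dedekind zeta functions}
The classical zero-free region for $\zeta_K$ has width comparable to $1/\log d_K$ near the real axis, but it allows one exceptional real zero $\beta$. Stark \cite{St} proved that if $\beta\ge 1-(4\,n!\log d_K)^{-1}$, then $\beta$ is a zero of the zeta function of a quadratic subfield. Exceptional zeros for quadratic fields were recently ruled out by OpenAI \cite{OAI}. Together these results give
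\begin{equation}\label{stark}
1-\beta\gtrsim\frac{1}{n!\,\log d_K}.
\end{equation}
The factor $n!$ comes from passing to the Galois closure. Stronger information on Dirichlet $L$-functions, such as a zero-free half-plane (see \cite{Liu} and the references therein), does not remove it from this argument. It can be reduced for towers of normal extensions \cite{St} and for solvable Galois groups \cite{Mu}. Our main result removes it for all fields.

\begin{theorem}[No exceptional zeros]\label{Thm_zero}
There is an absolute, effectively computable constant $c>0$ such that, for every number field $K\ne\Q$,
$$\zeta_K(s)\neq0\qquad\text{for}\quad |s-1|\le\frac{c}{\log d_K}.$$
Moreover, with an absolute implied constant,
\begin{equation}\label{logder}
\left|\frac{\zeta_K'}{\zeta_K}(\sigma)+\frac1{\sigma-1}\right|\lesssim\log d_K\qquad\text{for}\quad 1<\sigma\le2.
\end{equation}
\end{theorem}

\noindent{\sc Remarks}: (i) Let $\chi$ be a quadratic Hecke character of $K$ of conductor $\mathfrak q$. Then $\zeta_K(s)L(s,\chi)$ is the zeta function of a field of discriminant $d_K^2\Nm\mathfrak q$. Hence $L(s,\chi)$ has no zero within $c/\log(d_K^2\Nm\mathfrak q)$ of $s=1$.

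\smallskip

\noindent(ii) Letting $\sigma\to1$ in \eqref{logder} shows that the Euler--Kronecker constant of $K$ is $O(\log d_K)$. The lower bound was known; see \cite{Ih}.

\subsection{Sign uncertainty and small primes}
An exceptional zero would force $K$ to have few prime ideals of small norm, and we prove Theorem \ref{Thm_zero} by producing many. Let $C$ be a non-empty set of automorphisms of $K$. For a prime ideal $\p$ of $K$, write $p$ for the rational prime below it. Let $\mc P(C)$ be the set of $\p$ with $p\nmid d_K$ for which some $\sigma\in C$ satisfies
$$\sigma(x)\equiv x^p\pmod{\p}\qquad\text{for all }x\in\mc O_K.$$
If $C$ consists of the identity alone, these primes have degree one.

\begin{theorem}[Small primes]\label{Thm_primes}
There is an absolute, effectively computable constant $c_1$ such that, for every number field $K$ of degree $n\ge2$, every $C$ as above and every $X\ge1$,
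$$\sum_{\substack{\p\in\mc P(C)\\ p\le X}}\frac{\log\Nm\p}{p}\ \ge\ \frac{|C|}{4}\log\frac{X}{n^2}-c_1\log d_K.$$
\end{theorem}

The proof uses a non-zero determinant of monomials in the conjugates of integers of an auxiliary field. Some conjugates are omitted, and one is given a much larger degree than the rest. The size of the determinant is then compared with the divisibility imposed by Frobenius congruences. This strategy is not ours: as we recall it, it is the strategy of \cite{OAI}, where it is carried out in a biquadratic field. An earlier use of Frobenius congruences in a determinant is the proof of Dobrowolski's theorem by Cantor and Straus \cite{CS}. We use no result from these two papers.

\smallskip

The new difficulty is the dependence on the degree. A loss of a power of $n$ in the size of the integers would cost $n\log n$ in Theorem \ref{Thm_primes}, and this can exceed $\log d_K$. Sign uncertainty avoids such losses, as the following model shows. Let $\Lambda\subset\R^m$ be a lattice whose dual has minimal length $\lambda$, and let $P\ne0$ be a homogeneous polynomial of degree $k$. Put $\nu=k+\frac m2-1$ and take $r>\mathfrak j_{\nu,1}/(\pi\lambda)$, where $\mathfrak j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$. The solution of the extremal problem for power weights \cite[Corollary 5]{CIR} provides an even function $U$ of exponential type $\pi\lambda$ such that
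$$(|\x|^2-r^2)\,|U(|\x|)|^2\,|P(\x)|^2$$
has a negative integral. By Poisson summation its sum over $\Lambda$ is also negative. Hence $P$ is non-zero at a lattice point of length less than $r$. Proposition \ref{Prop_zero} below is a version of this argument that also exploits holomorphy in some of the variables. For that purpose we replace $U$ by a Gaussian, in the spirit of Banaszczyk \cite{Ba}.

\subsection{Discriminants}
The constant in \eqref{odlyzko} is $22.38\ldots$ for totally complex fields and $60.83\ldots$ for totally real fields. Under GRH, Serre obtained $44.76\ldots$ and $215.33\ldots$ instead; see \cite{Od2}. To our knowledge, the unconditional constants have not been improved since the 1970s.

\begin{theorem}[Beyond Odlyzko's bound]\label{Thm_disc}
There are absolute constants $\eta>0$ and $n_0$ such that every number field of degree $n\ge n_0$ satisfies
$$\rd_K\ \ge\ (1+\eta)\,4\pi e^{\gamma}\,e^{r_1/n}.$$
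\end{theorem}

The number $\eta$ given by the proof is very small, and we have not computed it. Near equality in \eqref{odlyzko} would push almost all zeros of bounded height to the edges of the critical strip. We exclude this with the next estimate. For a fixed field, the exponent $n/6$ is due to Heath-Brown \cite{HB}; what we need is uniformity in the degree.

\begin{theorem}[Uniform Weyl bound]\label{Thm_weyl}
There is an absolute constant $c_2$ such that, for every number field $K$ of degree $n\ge2$ and every $T\ge3$,
$$\big|\zeta_K(\tfrac12+iT)\big|\le d_K^{\,c_2}\,\big(T^{1/6}\log T\big)^n.$$
\end{theorem}

\subsection{Applications}
We give three consequences of Theorems \ref{Thm_zero} and \ref{Thm_primes}.

\subsubsection{The Brauer--Siegel conjecture}
Let $h_K$ be the class number, $R_K$ the regulator, and $\kappa_K$ the residue of $\zeta_K$ at $s=1$. Brauer \cite{Br} proved that $\log(h_KR_K)\sim\log\sqrt{d_K}$ as $\rd_K\to\infty$, for fields that are normal over $\Q$ or have bounded degree.

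Tsfasman and Vl\u{a}du\c{t} \cite{TV} proposed a formula that also covers bounded root discriminants. Put $g_K:=\log\sqrt{d_K}$ and let $N_q(K)$ be the number of prime ideals of norm $q$. A sequence of pairwise non-isomorphic fields is {\it asymptotically exact} if the limits
$$\phi_\R:=\lim\frac{r_1}{g_K},\qquad\phi_\C:=\lim\frac{r_2}{g_K},\qquad\phi_q:=\lim\frac{N_q(K)}{g_K}$$
exist for all prime powers $q$. Their formula, \eqref{TVformula} below, was known under GRH \cite{TV} and under restrictions on the Galois structure; see, for instance, \cite{Di,TV,Zy}.

\begin{corollary}\label{Cor_BS}
For every number field $K\neq\Q$ we have
\begin{equation}\label{BS}
\kappa_K\gtrsim\frac1{\log d_K}\qquad\text{and}\qquad\frac{\log(h_KR_K)}{g_K}=1+O\left(\frac{\log\log(3\,\rd_K)}{\log\rd_K}\right).
\end{equation}
Along every asymptotically exact sequence,
\begin{equation}\label{TVformula}
\lim\frac{\log(h_KR_K)}{g_K}=1+\sum_q\phi_q\log\frac q{q-1}-\phi_\R\log2-\phi_\C\log2\pi.
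\end{equation}
\end{corollary}

\subsubsection{Class numbers of CM fields}
A CM field $K$ is a totally complex quadratic extension of a totally real field $K^+$. Extending the class number problem of Gauss, Stark \cite{St} conjectured that only finitely many CM fields, of all degrees together, have a given class number. The work of Stark and Odlyzko \cite{Od1} gives this under GRH or Artin's conjecture, and for towers of normal extensions. Murty \cite{Mu} treated fields with solvable normal closure.

\begin{corollary}\label{Cor_CM}
There is an absolute constant $\delta>0$ such that every CM field satisfies
$$h_K\ \ge\ h_K/h_{K^+}\ \gtrsim\ d_K^{\,\delta}.$$
In particular, only finitely many CM fields have a given class number.
\end{corollary}

\subsubsection{The least prime in the Chebotarev density theorem}
Let $K/k$ be a Galois extension, with $n=[K:\Q]\ge2$, and let $C$ be a non-empty union of conjugacy classes of its Galois group. Lagarias, Montgomery and Odlyzko \cite{LMO} found a prime of $k$ with Frobenius class in $C$ and norm at most $d_K^{O(1)}$. The exponent can be reduced when a large abelian subgroup meets $C$; see \cite{TZ}. We gain the size of $C$ itself.

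\begin{corollary}\label{Cor_Cheb}
There is a prime of $k$ of degree one, unramified in $K$, whose Frobenius class lies in $C$ and whose norm is at most
$$n^2\,d_K^{\,c_3/|C|},$$
where $c_3$ is an absolute constant.
\end{corollary}

\noindent{\sc Remark}: If $\rd_K$ and $n/|C|$ are bounded, this is $O((\log d_K)^2)$. That is the order of the bound of Lagarias and Odlyzko \cite{LO} under GRH.

\subsection{Notation}
We write $A\lesssim B$, or $A=O(B)$, when $|A|$ is at most a constant times $B$. {\it All implied constants are absolute and effectively computable.} By Minkowski's theorem, $n\lesssim\log d_K$ for $K\ne\Q$, so a factor $e^{O(n)}$ can be absorbed in $d_K^{O(1)}$. We identify $\C$ with the Euclidean plane, normalize the Fourier transform by $\widehat F(\bxi)=\int F(\x)e^{-2\pi i\x\cdot\bxi}\,\d\x$, and write $\Lambda^*$ for the dual of a lattice $\Lambda$. Sums over $\rho$ run over the non-trivial zeros of $\zeta_K$, with multiplicity.

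\section{Sign uncertainty and zero estimates}

\subsection{Preliminaries}
For functions on a Euclidean space we write
$$\langle P,Q\rangle:=\int P(\x)\,\overline{Q(\x)}\,e^{-\pi|\x|^2}\d\x,\qquad\|P\|^2:=\langle P,P\rangle,\qquad e_{\bxi}(\x):=e^{-2\pi i\x\cdot\bxi}.$$
The following estimates are standard facts about Hermite expansions and the Fock space. The bound in (iii) does not depend on the degree, and this is how we gain from an omitted conjugate.

\begin{lemma}\label{Lem_gauss}
Let $P$ and $Q$ be complex polynomials of degree at most $k$ on $\R^N$.
\begin{itemize}
\item[(i)] We have $\pi\,\big\||\x|P\big\|^2\le(2k+N)\|P\|^2$.
\item[(ii)] For every $W\ge1$ we have $|\langle e_{\bxi}P,Q\rangle|\le\exp\big((4k-\tfrac\pi2|\bxi|^2)/W\big)\,\|P\|\,\|Q\|$.
\item[(iii)] If $\R^N=\C$ and $P,Q$ are holomorphic, then $|\langle e_\xi P,Q\rangle|\le e^{-\pi|\xi|^2/2}\,\|P\|\,\|Q\|$.
\end{itemize}
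\end{lemma}

\begin{proof}
The function $Pe^{-\pi|\x|^2/2}$ is a combination of eigenfunctions of $-\Delta+\pi^2|\x|^2$ with eigenvalues $\pi(2j+N)$, $j\le k$. Since $-\Delta\ge0$, this gives (i).

The same Hermite expansion gives $\|\nabla P\|^2\le2\pi k\|P\|^2$. Taylor's formula then yields $\|P(\cdot\pm i\bxi)\|\le e^{\sqrt{2\pi k}\,|\bxi|}\|P\|$. Shifting the contour of integration, we find
$$|\langle e_{\bxi}P,Q\rangle|=e^{-\pi|\bxi|^2}\big|\langle P(\cdot-i\bxi),Q(\cdot+i\bxi)\rangle\big|\le e^{4k-\pi|\bxi|^2/2}\,\|P\|\,\|Q\|,$$
because $2\sqrt{2\pi k}\,|\bxi|\le4k+\frac\pi2|\bxi|^2$. A weighted geometric mean of this bound and the trivial bound $\|P\|\|Q\|$ gives (ii).

For (iii), let $w:=-i\xi$ and $f(z):=P(z)e^{-\pi z\bar w}$. On holomorphic functions, multiplication by $\pi z$ is adjoint to differentiation. Expanding the exponential, we get
$$\langle e_\xi P,Q\rangle=\langle f,e^{\pi z\bar w}Q\rangle=\langle f(\cdot+w),Q\rangle.$$
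Since $|f(z+w)|^2e^{-\pi|z|^2}=e^{-\pi|w|^2}|P(z+w)|^2e^{-\pi|z+w|^2}$, we have $\|f(\cdot+w)\|=e^{-\pi|\xi|^2/2}\|P\|$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The zero estimate}
Let $F$ be a totally complex field of degree $2m\ge4$, with embeddings $\tau_1,\bar\tau_1,\dots,\tau_m,\bar\tau_m$. We associate the variable $z_j$ with $\tau_j$ and the variable $\bar z_j$ with $\bar\tau_j$.

\begin{proposition}\label{Prop_zero}
Let $\Omega$ be a set of embeddings of $F$ containing neither $\tau_1$ nor $\bar\tau_1$. Let $U$ and $V$ be positive integers, and put
\begin{equation}\label{defB}
B:=5\,\big(d_F\,U^2\,V^{2m-2-|\Omega|}\big)^{1/(2m)}.
\end{equation}
Let $P\ne0$ be a polynomial in $z_1,\bar z_1,\dots,z_m,\bar z_m$ that does not involve the variables associated with $\Omega$. Assume that $P$ has degree less than $U$ in $(z_1,\bar z_1)$, and total degree at most $2mV$ in the other variables. Then there exists $\theta\in\mc O_F$ such that
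$$P(\tau_1\theta,\dots,\tau_m\theta)\ne0\qquad\text{and}\qquad\frac1m\sum_{j=1}^m|\tau_j\theta|^2\le B^2.$$
\end{proposition}

\begin{proof}
{\it Step 1: the lattice.} For $i=0,1,2$, let $J_i$ be the set of $j\ge2$ for which exactly $i$ of the embeddings $\tau_j,\bar\tau_j$ lie outside $\Omega$. After relabeling, we may assume that $\bar\tau_j\in\Omega$ for $j\in J_1$. Define
$$(\alpha_j,\beta_j):=(U,U),\ (V,V),\ (V,1),\ (1,1)\qquad\text{for}\quad j=1,\ j\in J_2,\ j\in J_1,\ j\in J_0,$$
respectively. Then $\prod_j\alpha_j\beta_j=U^2V^{2m-2-|\Omega|}$. Put $S:=2B/5$ and
$$\Lambda:=\Big\{\big(\sqrt{\alpha_j}\,\tau_j\theta/S\big)_{j=1}^m:\theta\in\mc O_F\Big\}\subset\C^m,\qquad q(\z):=\sum_{j=1}^m\frac{|z_j|^2}{\alpha_j},\qquad q^*(\bxi):=\sum_{j=1}^m\frac{|\xi_j|^2}{\beta_j}.$$
Rescaling the variables preserves the hypotheses on $P$, and $6S^2\le B^2$. It therefore suffices to find $\z\in\Lambda$ with $P(\z)\neq0$ and $q(\z)<6m$.

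The vectors of $\Lambda^*$ have coordinates $\xi_j=2S\,\overline{\tau_j\omega}/\sqrt{\alpha_j}$, with $\omega$ in the inverse different of $F$. If $\omega\ne0$, then $\prod_j|\tau_j\omega|^2\ge1/d_F$. The inequality of arithmetic and geometric means gives
\begin{equation}\label{dualmin}
q^*(\bxi)\ge4mS^2\Big(d_F\prod_j\alpha_j\beta_j\Big)^{-1/m}=16m\qquad\text{for}\quad0\neq\bxi\in\Lambda^*.
\end{equation}

\smallskip

\noindent{\it Step 2: an approximate quadrature formula.} Let $\mc V$ be the tensor product of the following spaces:
\begin{itemize}
\item the polynomials of degree at most $U$ in $(z_1,\bar z_1)$;
\item the polynomials of total degree at most $2mV+1$ in $(z_j,\bar z_j)_{j\in J_2}$;
\item for each $j\in J_0\cup J_1$, the holomorphic polynomials in $z_j$.
\end{itemize}
The form $\langle e_{\bxi}\,\cdot\,,\cdot\rangle$ on $\mc V$ is the tensor product of the corresponding forms on the factors, so its norm is the product of their norms. We apply Lemma \ref{Lem_gauss} (ii) to the first two factors, with $W=U$ and $W=V$, and Lemma \ref{Lem_gauss} (iii) to the others. Since $4+(8m+4)\le12m$, this gives
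$$|\langle e_{\bxi}Q,Q\rangle|\le e^{12m-\frac\pi2q^*(\bxi)}\,\|Q\|^2\qquad\text{for}\quad Q\in\mc V.$$
By \eqref{dualmin} and a comparison of volumes, at most $(2l+3)^{2m}$ points of $\Lambda^*$ satisfy $q^*(\bxi)<16m(l+1)^2$. Hence
$$\sum_{0\ne\bxi\in\Lambda^*}e^{12m-\frac\pi2q^*(\bxi)}\le\sum_{l\ge1}\big((2l+3)^2e^{12-8\pi l^2}\big)^m\le\frac12.$$
If $D$ denotes the covolume of $\Lambda$, Poisson summation now yields
\begin{equation}\label{quadrature}
\tfrac12\|Q\|^2\le D\sum_{\z\in\Lambda}|Q(\z)|^2e^{-\pi|\z|^2}\le\tfrac32\|Q\|^2\qquad\text{for}\quad Q\in\mc V.
\end{equation}

\smallskip

\noindent{\it Step 3: a test function with one sign change.} Apply Lemma \ref{Lem_gauss} (i) separately to the variables indexed by $\{1\}$, by $J_1\cup J_2$ and by $J_0$. We obtain
$$\pi\sum_{j=1}^m\frac{\|z_jP\|^2}{\alpha_j}\le\Big(2+\frac{4mV+2|J_1\cup J_2|}{V}+2|J_0|\Big)\|P\|^2\le6m\|P\|^2.$$
The polynomials $P$ and $z_jP$ all belong to $\mc V$. So \eqref{quadrature} gives
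$$D\sum_{\z\in\Lambda}\big(q(\z)-6m\big)|P(\z)|^2e^{-\pi|\z|^2}\le\Big(\frac{9m}\pi-3m\Big)\|P\|^2<0.$$
Some term of the sum is negative. At that point $P(\z)\ne0$ and $q(\z)<6m$.
\end{proof}

\section{Determinants and the proofs of Theorems \ref{Thm_zero} and \ref{Thm_primes}}

\subsection{Proof of Theorem \ref{Thm_primes}}

\subsubsection{The auxiliary field}
Let $K':=K(\sqrt{-1})$ and $m:=[K':\Q]\in\{n,2n\}$. Then $\rd_{K'}\le2\,\rd_K$. Let $\ell$ be the least prime with $\sqrt\ell\notin K'$. If $\ell>2$, the preceding prime $\ell'$ exceeds $\ell/2$, and $\rd_{K'}\ge\sqrt{\ell'}$ because $\sqrt{\ell'}\in K'$. Thus $\ell\le2\,\rd_{K'}^2$ in all cases. The field $F:=K'(\sqrt\ell)$ is totally complex of degree $2m$, and $\rd_F\le2\sqrt\ell\,\rd_{K'}$. Therefore
\begin{equation}\label{rdF}
1+\log\rd_F\lesssim\log\rd_K.
\end{equation}

Fix an embedding $\tau_1$ of $F$. Let $\Omega$ be the set of embeddings $\tau\notin\{\tau_1,\bar\tau_1\}$ of $F$ whose restriction to $K$ equals $\tau_1\circ\sigma$ for some $\sigma\in C$. Exactly $|C|m/n$ embeddings of $K'$ have such a restriction, and each has two extensions to $F$. These two cannot be $\tau_1$ and $\bar\tau_1$, which differ on $\sqrt{-1}$. Hence
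\begin{equation}\label{sizeOmega}
|\Omega|\ge|C|m/n\ge1.
\end{equation}
Let $\mc T$ be the set of embeddings of $F$ outside $\Omega\cup\{\tau_1\}$. Let $L\subset\C$ be the Galois closure of $\tau_1(F)$ over $\Q$, with Galois group $G$. The degree of $L$ will cancel from all estimates.

\subsubsection{The determinant}
Let $V$ be a positive integer and put
$$H:=8m^2,\qquad t:=|\mc T|+2\le2m,\qquad k:=tV,\qquad U:=H(k+1)\le24m^3V.$$
Take variables $x$ and $\y=(y_\tau)_{\tau\in\mc T}$. Let $\mc M$ be the set of monomials $x^a\y^{\bb}$ with
$$\lfloor a/H\rfloor+|\bb|\le k,\qquad\text{where}\quad|\bb|:=\sum_{\tau\in\mc T}b_\tau,$$
and let $R:=|\mc M|$. We evaluate a monomial at $\theta\in\mc O_F$ by setting $x=\tau_1\theta$ and $y_\tau=\tau\theta$.

Every monomial in $\mc M$ has $a+|\bb|<U$ and $|\bb|\le2mV$. So Proposition \ref{Prop_zero} applies to every non-trivial linear combination of them. With $B$ as in \eqref{defB}, they are therefore linearly independent on the set of $\theta\in\mc O_F$ satisfying
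\begin{equation}\label{small}
\frac1{2m}\sum_{\tau:F\to\C}|\tau\theta|^2\le B^2.
\end{equation}
We can thus choose $\theta_1,\dots,\theta_R$ in this set so that
$$\Delta:=\det\big(M(\theta_j)\big)_{M\in\mc M,\ 1\le j\le R}$$
is a non-zero element of $\mc O_L$.

We need two moments of the exponent $a$. Write $\mathbb E$ for the average over $\mc M$, and set $A:=\mathbb E\,a$ and $a':=\lfloor a/H\rfloor$. The vector $(a',\bb,k-a'-|\bb|)$ is uniformly distributed over the $t$-tuples of non-negative integers with sum $k$. Hence
$$\mathbb E\,a'=\frac kt=V\qquad\text{and}\qquad\mathbb E\,a'(a'-1)=\frac{2k(k-1)}{t(t+1)}\le2V^2.$$
Since $Ha'\le a<H(a'+1)$, it follows that
\begin{equation}\label{moments}
A\ge HV,\qquad\mathbb E\,a^2\le H^2(2V^2+3V+1)\le6A^2,\qquad\frac kA\le\frac1{4m}.
\end{equation}
We now estimate from both sides the quantity
$$\mc D:=\frac{\log|\Nm_{L/\Q}\Delta|}{RA\,|G|}=\frac1{RA\,|G|}\sum_{g\in G}\log|g\Delta|.$$

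\subsubsection{The upper bound}
For $g\in G$ put $u_{g,j}:=|g\tau_1\theta_j|/B$. By \eqref{small}, every conjugate of $\theta_j$ has modulus at most $\sqrt m\,B$. The inequality $y\le e^{y-1}$ gives $u^a\le(a/A)^ae^{Au-a}$ for $u\ge0$, where $0^0=1$. So the entry of $g\Delta$ in row $x^a\y^{\bb}$ and column $j$ has modulus at most
$$(\sqrt m\,B)^k\cdot B^a(a/A)^ae^{-a}\cdot e^{Au_{g,j}}.$$
This is a product of a constant, a factor depending on the row, and a factor depending on the column. Expanding the determinant, and using $a\log(a/A)\le a^2/A$ and \eqref{moments}, we get
$$\log|g\Delta|\le R\log R+Rk\log(\sqrt m\,B)+RA\,(\log B+5)+A\sum_{j=1}^Ru_{g,j}.$$

As $g$ runs over $G$, the embedding $g\tau_1$ runs uniformly over the embeddings of $F$. By \eqref{small}, the average of $u_{g,j}$ over $g$ is at most $1$. Also $\log R\le2m\log U\lesssim A$. Therefore
$$\mc D\le\Big(1+\frac1{4m}\Big)\log B+O(1).$$
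From \eqref{defB} and $U\le24m^3V$ we have
$$\log B\le\Big(1-\frac{|\Omega|}{2m}\Big)\log V+\log\rd_F+O(1).$$
By \eqref{sizeOmega}, we have $(1+\frac1{4m})(1-\frac{|\Omega|}{2m})\le1-\frac{|\Omega|}{4m}\le1-\frac{|C|}{4n}$. Together with \eqref{rdF}, this proves
\begin{equation}\label{upper}
\mc D\le\Big(1-\frac{|C|}{4n}\Big)\log V+O(\log\rd_K).
\end{equation}

\subsubsection{The lower bound}
Let $p\nmid d_F$ be a prime with $H\le p\le HV$. It is unramified in $L$. Let $\PP$ be a prime of $L$ above $p$, with Frobenius element $\varphi\in G$, and put $\tau:=\varphi\tau_1$. Then
\begin{equation}\label{frob}
(\tau_1\theta)^p\equiv\tau\theta\pmod\PP\qquad\text{for all }\theta\in\mc O_F.
\end{equation}
Call $\PP$ {\it good} if $\tau\notin\Omega$.

Suppose that $\PP$ is good. Then $y_\tau$ is one of our variables, with the convention $y_{\tau_1}:=x$. Replace each monomial $x^a\y^{\bb}\in\mc M$ by
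$$x^{a-pl}(x^p-y_\tau)^l\,\y^{\bb},\qquad l:=\lfloor a/p\rfloor.$$
This polynomial equals $x^a\y^{\bb}$ plus an integer combination of the monomials $x^{a-pi}y_\tau^i\,\y^{\bb}$ with $1\le i\le l$. These monomials have smaller degree in $x$, and they lie in $\mc M$ because $p\ge H$. The replacement is thus a unitriangular row operation, and it does not change $\Delta$. By \eqref{frob}, the entries of the new row lie in $\PP^l$. We conclude that
\begin{equation}\label{valuation}
v_\PP(\Delta)\ge R\,\mathbb E\lfloor a/p\rfloor\ge RA\Big(\frac1p-\frac1A\Big).
\end{equation}

Suppose instead that $\PP$ is not good. Then \eqref{frob} shows that $\p:=\tau_1^{-1}(\PP)\cap\mc O_K$ belongs to $\mc P(C)$. A given prime $\p\mid p$ of $K$ arises in this way from a proportion $\log\Nm\p/(n\log p)$ of the primes $\PP\mid p$. So the proportion $w(p)$ of primes $\PP\mid p$ that are not good satisfies
\begin{equation}\label{bad}
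w(p)\log p\le\frac1n\sum_{\p\mid p,\ \p\in\mc P(C)}\log\Nm\p.
\end{equation}

The primes $\PP\mid p$ have equal norms, with product $p^{|G|}$. Since $\Delta$ is a non-zero algebraic integer, \eqref{valuation} gives
$$\mc D\ge\sum_{\substack{H\le p\le HV\\p\nmid d_F}}\big(1-w(p)\big)\Big(\frac1p-\frac1A\Big)\log p.$$
The estimates of Mertens and Chebyshev give
$$\sum_{H\le p\le HV}\frac{\log p}p=\log V+O(1)\qquad\text{and}\qquad\frac1A\sum_{p\le HV}\log p\lesssim1.$$
The primes dividing $d_F$ contribute at most $(\log d_F)/H\le\log\rd_F$ to the first of these sums. Let $\Sigma(X)$ denote the sum in Theorem \ref{Thm_primes}. Using \eqref{bad}, we obtain
\begin{equation}\label{lower}
\mc D\ge\log V-\frac1n\,\Sigma(HV)-O(\log\rd_K).
\end{equation}

\subsubsection{Conclusion}
Comparing \eqref{upper} and \eqref{lower}, and multiplying by $n$, we find
$$\Sigma(HV)\ge\frac{|C|}4\log V-O(\log d_K).$$
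Recall that $H\le32n^2$ and $|C|\le n\lesssim\log d_K$. If $X\ge H$, the theorem follows by taking $V=\lfloor X/H\rfloor\ge X/(64n^2)$. If $X<H$, the right-hand side in the theorem is negative once $c_1$ is large enough. \qed

\subsection{Proof of Theorem \ref{Thm_zero}}
Let
$$\xi_K(s):=s(s-1)\,d_K^{s/2}\,\big(\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2}\,\zeta_K(s).$$
The Hadamard factorization \cite[Theorem 5.6]{IK} gives
\begin{equation}\label{hadamard}
\Re\frac{\xi_K'}{\xi_K}(s)=\sum_\rho\Re\frac1{s-\rho}.
\end{equation}
In particular, for $1<\sigma\le2$,
\begin{equation}\label{Z}
Z(\sigma):=\sum_\rho\frac{\sigma-\Re\rho}{|\sigma-\rho|^2}=\frac{\zeta_K'}{\zeta_K}(\sigma)+\frac1{\sigma-1}+O(\log d_K).
\end{equation}
All terms of this sum are positive.

Apply Theorem \ref{Thm_primes} with $C=\{{\rm id}\}$. For $0<u\le1$, partial summation gives
$$-\frac{\zeta_K'}{\zeta_K}(1+u)\ge u\int_1^\infty\Sigma(X)\,X^{-1-u}\,\d X\ge\frac1{4u}-O(\log d_K).$$
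Hence $Z(1+u)\le\frac3{4u}+c_4\log d_K$ for an absolute $c_4\ge1$. With $u:=(20c_4\log d_K)^{-1}$, this says that $Z(1+u)\le\frac4{5u}$. A zero with $|1-\rho|\le u/5$ would contribute at least $\frac5{6u}$ to $Z(1+u)$, which is impossible. This proves the first assertion, with $c=1/(100c_4)$.

By \eqref{Z}, the second assertion amounts to $Z(\sigma)\lesssim\log d_K$. For $\sigma\ge\sigma_0:=1+1/\log d_K$ this follows from \eqref{Z}, since $\zeta_K'(\sigma)/\zeta_K(\sigma)<0$. For $1<\sigma<\sigma_0$, we have $|\sigma-\rho|\ge|1-\rho|\ge c/\log d_K$. Therefore $|\sigma_0-\rho|\le(1+1/c)|\sigma-\rho|$, and so $Z(\sigma)\le(1+1/c)^2Z(\sigma_0)$. \qed

\smallskip

Integrating \eqref{logder} gives a relation that we will use several times:
\begin{equation}\label{residue}
\log\kappa_K=\log\big(u\,\zeta_K(1+u)\big)+O(u\log d_K)\qquad\text{for}\quad0<u\le1.
\end{equation}

\section{Subconvexity and discriminants: proofs of Theorems \ref{Thm_disc} and \ref{Thm_weyl}}

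\subsection{Preliminaries}

\subsubsection{The explicit formula}
The next lemma is the usual proof of \eqref{odlyzko}, with the zeros and the primes retained.

\begin{lemma}[cf. \cite{Od2,Po}]\label{Lem_explicit}
For $0<u\le1$ let $F_u(x):=\sech(ux)\sech(x/2)$ and $\Phi_u(s):=\int_\R F_u(x)e^{(s-1/2)x}\,\d x$. Then $\Re\Phi_u(s)\ge0$ for $0\le\Re s\le1$, and
$$\log d_K\ge n\log(4\pi e^\gamma)+r_1+\sum_\rho\Re\Phi_u(\rho)+\sum_\p\sum_{j\ge1}\frac{4\log\Nm\p}{1+\Nm\p^j}\,\Nm\p^{-ju}-O\Big(u^2n+\frac1u\Big).$$
\end{lemma}

\begin{proof}
The function $\Re\Phi_u$ is bounded and harmonic in the strip. On both edges it equals $\int_\R\sech(ux)\cos(tx)\,\d x>0$, where $t=\Im s$. This proves the first claim. Weil's explicit formula, in the form given in \cite[Section 2]{Od2}, states that
\begin{align*}
\log d_K={}&\frac{\pi r_1}2+n\log(8\pi e^\gamma)-n\int_0^\infty\frac{1-F_u(x)}{2\sinh(x/2)}\,\d x-r_1\int_0^\infty\frac{1-F_u(x)}{2\cosh(x/2)}\,\d x\\
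&-4\int_0^\infty F_u(x)\cosh(x/2)\,\d x+\sum_\rho\Phi_u(\rho)+2\sum_\p\sum_{j\ge1}\frac{\log\Nm\p}{\Nm\p^{j/2}}\,F_u(j\log\Nm\p).
\end{align*}
The three integrals equal $\log2+O(u^2)$, $\frac\pi2-1+O(u^2)$ and $\frac{\pi}{2u}$, respectively. In the last sum we use $\sech(ux)\ge e^{-ux}$ for $x\ge0$.
\end{proof}

\subsubsection{Lattice sums}
Let $K_\R=\prod_vK_v$ be the product of the archimedean completions of $K$. Put $n_v:=[K_v:\R]$ and $\Nm(\x):=\prod_v|x_v|^{n_v}$, where $|\cdot|$ is the usual modulus. The next lemma lets us estimate one place at a time.

\begin{lemma}\label{Lem_sep}
Let $0<\varepsilon\le1$, and let $\Lambda\subset K_\R$ be a lattice with $\Nm(\x)\ge\varepsilon^n$ for all non-zero $\x\in\Lambda$. If the functions $G_v:[0,\infty)\to[0,\infty)$ are non-increasing, then
$$\sum_{\x\in\Lambda}\prod_vG_v(|x_v|)\le\Big(\frac2\varepsilon\Big)^n\prod_v\int_{K_v}G_v\big(\max\{|y|-1,0\}\big)\,\d y.$$
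\end{lemma}

\begin{proof}
Every non-zero $\x\in\Lambda$ has $\max_v|x_v|\ge\varepsilon$. Hence the sets $\{\y:\max_v|y_v-x_v|<\varepsilon/2\}$, for $\x\in\Lambda$, are disjoint. Each has volume at least $(\varepsilon/2)^n$, and on it $|y_v|-1\le|x_v|$ for all $v$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_weyl}}

\subsubsection{Hecke's integral}
Fix a smooth function $w\ge0$, compactly supported in $(1,2)$, with $\int w(r)\,\d r/r=1$. Define
$$f(\x):=\prod_vf_v(x_v),\qquad f_v(x):=w(|x|)\,|x|^{-in_vT},\qquad W(s):=\prod_v\int_0^\infty w(r)\,r^{n_vs}\,\frac{\d r}r.$$
Consider the lattices $\Lambda=(\Nm\mathfrak b)^{-1/n}\,\y\,\mathfrak b$, where $\mathfrak b$ is a fractional ideal and $\y\in K_\R$ has positive coordinates and $\Nm(\y)=1$. They have covolume $D=2^{-r_2}\sqrt{d_K}$. The norm is at least $1$ on $\Lambda\setminus\{0\}$ and at least $1/d_K$ on $\Lambda^*\setminus\{0\}$, so Lemma \ref{Lem_sep} applies to both lattices. For $Y>0$ put
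$$\Theta_\Lambda(Y):=\sum_{\x\in\Lambda}f(\x/Y),\qquad E_\Lambda(Y):=\Theta_\Lambda(Y)-D^{-1}Y^n\widehat f(0).$$

We sum over ideal classes and integrate over $\y$ modulo units. Hecke's unfolding then gives a finite positive measure $\mu$ on this family of lattices, independent of $T$, such that
$$\zeta_K(s)\,W(s-iT)=\int\!\!\int_0^\infty\Theta_\Lambda(X^{1/n})\,X^{-s}\,\frac{\d X}X\,\d\mu(\Lambda)\qquad\text{for}\quad\Re s>1.$$
We have $\Theta_\Lambda(Y)=0$ for $Y\le\frac12$, and $E_\Lambda$ is bounded by \eqref{long} below. By analytic continuation, the same formula holds for $0<\Re s<1$ with $E_\Lambda$ in place of $\Theta_\Lambda$. Comparing residues at $s=1$ when $T=0$ shows that $\mu$ has total mass $2^{-r_1}(2\pi)^{-r_2}D\kappa_K$. This is at most $d_K^{O(1)}$ by \eqref{residue}. Since $W(\frac12)\ge1$, we obtain
\begin{equation}\label{hecke}
\big|\zeta_K(\tfrac12+iT)\big|\le d_K^{O(1)}\,\sup_\Lambda\int_0^\infty|E_\Lambda(X^{1/n})|\,X^{-1/2}\,\frac{\d X}X.
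\end{equation}

\subsubsection{Long sums}
The Hessian of $\log|x|$ is non-degenerate on $K_v\setminus\{0\}$. Stationary phase, together with integration by parts when $|\xi|/T$ is large, gives
\begin{equation}\label{statphase}
|\widehat{f_v}(\xi)|\lesssim T^{-n_v/2}\,(1+|\xi|/T)^{-5}.
\end{equation}
We claim that, for every $\lambda>0$,
$$\sum_{0\ne\bxi\in\Lambda^*}\prod_v(1+|\xi_v|/\lambda)^{-5}\le d_K^{O(1)}\lambda^n.$$
For $\lambda\ge1$ this follows from Lemma \ref{Lem_sep}. For $\lambda<1$, the summand is at most $\lambda^n\Nm(\bxi)^{-1}\prod_v(1+|\xi_v|)^{-3}$, and we use $\Nm(\bxi)\ge1/d_K$ and the same lemma. Taking $\lambda=T/Y$, Poisson summation yields
\begin{equation}\label{long}
|E_\Lambda(Y)|\le D^{-1}Y^n\sum_{0\ne\bxi\in\Lambda^*}|\widehat f(Y\bxi)|\le d_K^{O(1)}\,T^{n/2}\qquad\text{for all }Y>0.
\end{equation}

\subsubsection{Short sums}
We next prove that
\begin{equation}\label{short}
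|\Theta_\Lambda(Y)|\le d_K^{O(1)}\big(YT^{1/3}\log T\big)^{n/2}\qquad\text{for}\quad\tfrac12\le Y\le T^{2/3}.
\end{equation}
Lemma \ref{Lem_sep} gives $|\Theta_\Lambda(Y)|\le e^{O(n)}Y^n$, which suffices if $Y\le T^{1/3}$ or $T\le64$. Otherwise, put $M:=YT^{-1/3}$. Then $1\le M\le Y/4$ and $T/Y^2\ge1/M$.

On each of $\R$ and $\C$, fix a smooth function $\psi$ of integral $1$ supported in the open unit ball. For $\x\in K_\R$ define
$$g_v(z):=f_v(z/Y)\,\psi\big((z-x_v)/M\big),\qquad S(\x):=\sum_{\z\in\Lambda}\prod_vg_v(z_v).$$
Then $\Theta_\Lambda(Y)=M^{-n}\int S(\x)\,\d\x$, and $S$ is supported where $Y/2\le|x_v|\le3Y$ for all $v$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\Theta_\Lambda(Y)|^2\le e^{O(n)}\,Y^nM^{-2n}\int|S(\x)|^2\,\d\x.
\end{equation}
Expanding the square and applying Poisson summation, we get
$$|S(\x)|^2=\frac1D\sum_{\h\in\Lambda}\sum_{\bxi\in\Lambda^*}\prod_vI_v,\qquad I_v:=\int_{K_v}g_v(z+h_v)\,\overline{g_v(z)}\,e^{-2\pi iz\cdot\xi_v}\,\d z.$$
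Here $I_v=0$ unless $|h_v|\le2M$.

Let $Q(z)$ be the quadratic Taylor polynomial of $-n_vT\log|z|$ at $x_v$. Since $T(M/Y)^3=1$, we can write $g_v(z)=e^{iQ(z)}G((z-x_v)/M)$, where $G$ is supported in the unit ball and its derivatives of order at most $6$ are $O(1)$. The difference $Q(z+h_v)-Q(z)$ equals $2\pi z\cdot\omega$ plus a constant, where $\overline\omega=n_vTh_v/(2\pi x_v^2)$. Integration by parts gives
$$|I_v|\lesssim M^{n_v}\big(1+M|\xi_v-\omega|\big)^{-6}.$$
Put $\nu_v:=T|h_v|/Y^2+1/M$. Since $|\omega|\lesssim\nu_v$, we have
$$\big(1+M|\xi_v-\omega|\big)^{-3}\lesssim\big(1+|\xi_v|/\nu_v\big)^{-3}.$$
If $h_v\ne0$, the map $x_v\mapsto\omega$ is two-to-one, with Jacobian comparable to $(T|h_v|/Y^3)^{n_v}$. Changing variables, or estimating trivially, we find
$$\int_{Y/2\le|x_v|\le3Y}\frac{M^{n_v}\,\d x_v}{(1+M|\xi_v-\omega|)^3}\lesssim\min\Big\{\frac{Y^3}{T|h_v|},\,MY\Big\}^{n_v}\lesssim\Big(\frac Y{\nu_v}\Big)^{n_v}.$$
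Therefore $\int|I_v|\,\d x_v\lesssim(Y/\nu_v)^{n_v}(1+|\xi_v|/\nu_v)^{-3}$. Summing over $\bxi$ with Lemma \ref{Lem_sep}, we obtain
$$\int|S(\x)|^2\,\d\x\le d_K^{O(1)}\,Y^n\sum_{\substack{\h\in\Lambda\\ \max_v|h_v|\le2M}}\ \prod_v\Big(1+\frac1{\nu_v}\Big)^{n_v}.$$
Now $\nu_v\ge(1+|h_v|)/M$ and $1+|h_v|\le3M$, so $1+1/\nu_v\le4M/(1+|h_v|)$. By Lemma \ref{Lem_sep}, the sum over $\h$ is at most $e^{O(n)}(M\log T)^n$. Inserting this in \eqref{CS} proves \eqref{short}.

\subsubsection{Conclusion}
By \eqref{long}, the range $X\ge T^{2n/3}$ contributes at most $d_K^{O(1)}T^{n/6}$ to \eqref{hecke}. In the range $X\le T^{2n/3}$, the term $D^{-1}X\widehat f(0)$ contributes at most $e^{O(n)}$ by \eqref{statphase}. In the same range, $\Theta_\Lambda$ contributes at most $d_K^{O(1)}T^{n/6}(\log T)^{n/2+1}$ by \eqref{short}. Since $n\ge2$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{Thm_disc}}
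We shall take $\eta\le\frac12$. We may therefore assume that $\rd_K\le100$, so that $\log d_K\lesssim n$.

\subsubsection{Zeros away from the edges}
For $T\ge2$, the number of zeros with $|\Im\rho|\le T$ is
$$\frac T\pi\log\Big(d_K\Big(\frac T{2\pi e}\Big)^n\Big)+O(\log d_K+n\log T);$$
see \cite[Theorem 5.8]{IK}. Let $T$ be large, and let $\mc Z$ be the multiset of zeros with $T<\Im\rho\le2T$. Then
\begin{equation}\label{count}
|\mc Z|=\frac{nT}{2\pi}\big(\log T+O(1)\big),
\end{equation}
and there are $O(n\log(|t|+2))$ zeros with $|\Im\rho-t|\le1$. From \eqref{hadamard} we have, for almost every $t$,
\begin{equation}\label{littlewood}
\log\left|\frac{\xi_K(2+it)}{\xi_K(\frac12+it)}\right|=\sum_\rho\log\left|\frac{2+it-\rho}{\frac12+it-\rho}\right|.
\end{equation}

We integrate \eqref{littlewood} over $[T,2T]$. By Stirling's formula, the bound $|\zeta_K(2+it)|\ge\zeta(2)^{-n}$ and Theorem \ref{Thm_weyl}, the integral of the left-hand side is at least
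$$\big(\tfrac34-\tfrac16\big)\,nT\log T-O(nT\log\log T).$$
Write $\beta=\Re\rho$. Each term on the right-hand side of \eqref{littlewood} is non-negative, is at most $2(t-\Im\rho)^{-2}$, and has integral $\pi(2-\beta-|\beta-\frac12|)$ over $\R$. The zeros outside $\mc Z$ thus contribute $O(n\log^2T)$. By the functional equation, the mean of $\beta$ over $\mc Z$ is $\frac12$. Hence
$$\pi\sum_{\rho\in\mc Z}\big(\tfrac32-|\beta-\tfrac12|\big)\ge\tfrac7{12}\,nT\log T-O(nT\log\log T).$$
Dividing by \eqref{count}, we arrive at
$$\frac1{|\mc Z|}\sum_{\rho\in\mc Z}|\beta-\tfrac12|\le\frac13+O\Big(\frac{\log\log T}{\log T}\Big).$$
Fix an absolute $T$ for which the right-hand side is at most $0.36$ and $|\mc Z|\ge10n$. Then at most nine tenths of the zeros in $\mc Z$ have $|\beta-\frac12|\ge0.4$. So $\zeta_K$ has at least $n$ zeros in the fixed rectangle
$$\mc R:=\{s:\ 0.1\le\Re s\le0.9,\ \ T\le\Im s\le2T\}.$$

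\subsubsection{Conclusion}
As $u\to0$, the functions $\Phi_u$ converge uniformly on $\mc R$ to $2\pi/\sin(\pi s)$. The real part of this function is at least some absolute $\eta_0>0$ on $\mc R$. Lemma \ref{Lem_explicit} with $u=n^{-1/3}$ now gives
$$\log\rd_K\ge\log(4\pi e^\gamma)+\frac{r_1}n+\eta_0-o(1)\qquad(n\to\infty).$$
The theorem follows with $\eta=\frac12\min\{\eta_0,1\}$. \qed

\section{Applications}

\subsection{Proof of Corollary \ref{Cor_BS}}
The class number formula reads
$$\kappa_K=\frac{2^{r_1}(2\pi)^{r_2}h_KR_K}{w_K\sqrt{d_K}},$$
where the number $w_K$ of roots of unity in $K$ satisfies $w_K\lesssim n^2$. We also have
\begin{equation}\label{euler}
1\le\zeta_K(1+u)\le(1+1/u)^n.
\end{equation}
Taking $u=1/\log d_K$ in \eqref{residue} gives $\kappa_K\gtrsim1/\log d_K$. Taking $u=1/\log(3\,\rd_K)$ gives $\log\kappa_K\le O(n\log\log(3\,\rd_K))$. Both $n$ and $\log\log d_K$ are also $O(n\log\log(3\,\rd_K))$, so \eqref{BS} follows.

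Now consider an asymptotically exact sequence. Hermite's theorem shows that $g_K\to\infty$. Since $N_q(K)\le n\lesssim g_K$, dominated convergence gives, for each fixed $0<u\le1$,
$$\lim\frac{\log\zeta_K(1+u)}{g_K}=\sum_q\phi_q\log\frac1{1-q^{-1-u}}.$$
By \eqref{residue}, the sequence $(\log\kappa_K)/g_K$ is bounded, and each of its limit points differs from this sum by $O(u)$. Letting $u\to0$, monotone convergence yields
$$\lim\frac{\log\kappa_K}{g_K}=\sum_q\phi_q\log\frac q{q-1}.$$
The class number formula turns this into \eqref{TVformula}. \qed

\subsection{Proof of Corollary \ref{Cor_CM}}
We follow the approach of Stark and Odlyzko \cite{Od1,St}, with \eqref{residue} as the new input. Write $k=K^+$ and $m=[k:\Q]$. The relative class number formula states that
$$\frac{h_K}{h_k}=\frac{Q_Kw_K}{(2\pi)^m}\,\sqrt{\frac{d_K}{d_k}}\ \frac{\kappa_K}{\kappa_k},$$
where $Q_K\in\{1,2\}$ is the Hasse unit index. By Corollary \ref{Cor_BS},
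\begin{equation}\label{hminus}
\frac{h_K}{h_k}\gtrsim\frac1{\log d_K}\Big(\frac{d_K}{d_k^2}\Big)^{1/2}\,Y_k,\qquad\text{where}\quad Y_k:=\frac{\sqrt{d_k}}{(2\pi)^m\kappa_k}.
\end{equation}
It suffices to prove that $Y_k\gtrsim d_k^{\delta_0}$ for an absolute $0<\delta_0\le1$. Indeed, $d_K\ge d_k^2$, so \eqref{hminus} then gives $h_K/h_k\gtrsim d_K^{\delta_0/2}/\log d_K$. We may assume that $k\neq\Q$.

Apply Lemma \ref{Lem_explicit} to the totally real field $k$. For integers $q\ge2$ and $j\ge1$ we have
$$\frac{4\log q}{1+q^j}\ge\frac2{jq^j},$$
except when $(q,j)=(2,1)$, where the inequality fails by less than $0.08$. The field $k$ has at most $m$ primes of norm $2$, and $4\pi e^{\gamma+1-0.08}>56$. Hence
$$\log d_k\ge m\log56+2\log\zeta_k(1+u)-O(u^2m+1/u).$$
We combine this with \eqref{residue}, taking $u=(\log d_k)^{-1/2}$. Since $\frac12\log56-\log2\pi>\frac16$, we obtain
$$\log Y_k\ge\frac m6-O\big(\sqrt{\log d_k}\,\big).$$
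On the other hand, \eqref{residue} and \eqref{euler}, with a small absolute value of $u$, give
$$\log Y_k\ge\frac14\log d_k-O(m).$$
A suitable convex combination of these two inequalities eliminates $m$. It leaves $\log Y_k\ge2\delta_0\log d_k-O(\sqrt{\log d_k})$ for an absolute $0<\delta_0\le1$, and so $Y_k\gtrsim d_k^{\delta_0}$. The finiteness statement follows from Hermite's theorem. \qed

\subsection{Proof of Corollary \ref{Cor_Cheb}}
Take $c_3>4c_1$ and $X=n^2d_K^{c_3/|C|}$. The right-hand side in Theorem \ref{Thm_primes} is then positive, so there exists $\p\in\mc P(C)$ with $p\le X$. Let $\sigma\in C$ satisfy $\sigma(x)\equiv x^p\pmod\p$ on $\mc O_K$, and put $\mathfrak q:=\p\cap\mc O_k$. Since $\sigma$ fixes $k$, we have $x^p\equiv x\pmod{\mathfrak q}$ on $\mc O_k$. Hence $\Nm\mathfrak q=p$. The prime $\mathfrak q$ is unramified in $K$ because $p\nmid d_K$, and $\sigma$ is the Frobenius element of $\p$ over $\mathfrak q$. \qed

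\begin{thebibliography}{99}

\bibitem{Ba} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, Math. Ann. 296 (1993), 625--635.

\bibitem{BCK} J. Bourgain, L. Clozel and J.-P. Kahane, Principe d'Heisenberg et fonctions positives, Ann. Inst. Fourier 60 (2010), 1215--1232.

\bibitem{Br} R. Brauer, On the zeta-functions of algebraic number fields I, II, Amer. J. Math. 69 (1947), 243--250; 72 (1950), 739--746.

\bibitem{CS} D. C. Cantor and E. G. Straus, On a conjecture of D. H. Lehmer, Acta Arith. 42 (1982), 97--100.

\bibitem{CIR} E. Carneiro, T. Ismoilov and A. P. Ramos, Sign uncertainty and de Branges spaces, arXiv:2408.01186.

\bibitem{Di} A. B. Dixit, On the generalized Brauer--Siegel theorem for asymptotically exact families with solvable Galois closure, Int. Math. Res. Not. (2021).

\bibitem{HB} D. R. Heath-Brown, The growth rate of the Dedekind zeta-function on the critical line, Acta Arith. 49 (1988), 323--339.

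\bibitem{Ih} Y. Ihara, On the Euler--Kronecker constants of global fields and primes with small norms, in {\it Algebraic Geometry and Number Theory}, Progr. Math. 253, Birkh\"auser, 2006, 407--451.

\bibitem{IK} H. Iwaniec and E. Kowalski, {\it Analytic Number Theory}, AMS Colloquium Publications 53, 2004.

\bibitem{LMO} J. C. Lagarias, H. L. Montgomery and A. M. Odlyzko, A bound for the least prime ideal in the Chebotarev density theorem, Invent. Math. 54 (1979), 271--296.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, Effective versions of the Chebotarev density theorem, in {\it Algebraic Number Fields}, Academic Press, 1977, 409--464.

\bibitem{Liu} B. Liu, Improved zero-free half-planes for the quasi-Riemann hypothesis, arXiv:2610.12234.

\bibitem{Mu} V. K. Murty, Class numbers of CM-fields with solvable normal closure, Compositio Math. 127 (2001), 273--287.

\bibitem{Od1} A. M. Odlyzko, Some analytic estimates of class numbers and discriminants, Invent. Math. 29 (1975), 275--286.

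\bibitem{Od2} A. M. Odlyzko, Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results, S\'em. Th\'eor. Nombres Bordeaux (2) 2 (1990), 119--141.

\bibitem{OAI} OpenAI, Uniform exclusion of Landau--Siegel zeros, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Po} G. Poitou, Minorations de discriminants (d'apr\`es A. M. Odlyzko), S\'eminaire Bourbaki 1975/76, Exp. 479.

\bibitem{St} H. M. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. 23 (1974), 135--152.

\bibitem{TZ} J. Thorner and A. Zaman, An explicit bound for the least prime ideal in the Chebotarev density theorem, Algebra Number Theory 11 (2017), 1135--1197.

\bibitem{TV} M. A. Tsfasman and S. G. Vl\u{a}du\c{t}, Infinite global fields and the generalized Brauer--Siegel theorem, Mosc. Math. J. 2 (2002), 329--402.

\bibitem{Zy} A. Zykin, The Brauer--Siegel and Tsfasman--Vl\u{a}du\c{t} theorems for almost normal extensions of number fields, Mosc. Math. J. 5 (2005), 961--967.

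\end{thebibliography}

\end{document}
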